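\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\hH}{\mathbf{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\mathrm{wt}}

\title{Local Max-Cut in Smoothed Almost-Linear Time\\ on Graphs of Small Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local search for max-cut can take exponentially many steps, yet it is very fast in practice. Angel, Bubeck, Peres and Wei conjectured that on the complete graph with randomly perturbed weights it stops after a quasi-linear number of steps, and suggested that the same might be true on every graph. We show that for general graphs the answer is governed by the maximum degree $\Delta$. If the weights have density at most $\phi$, then every implementation of the FLIP algorithm stops within $\phi\, n\,(\Delta 2^{\sqrt{\log n}})^{O(\log\log n)}$ steps, with high probability and in expectation. This is $\phi\, n^{1+o(1)}$ whenever $\Delta\le n^{o(1/\log\log n)}$. Conversely, for every $\Delta\ge6$ there are instances with $\phi=O(\log n)$ on which some implementation takes $n\,(\Delta 2^{\sqrt{\log n}})^{\Omega(1)}$ steps. For bounded degree and $\phi$ of order $\log n$ we obtain the sharp answer $n\,2^{\Theta(\sqrt{\log n})}$, which is almost linear but not quasi-linear.
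\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most $\Delta$, where $2\le\Delta\le n$. Given edge weights $X\in[-1,1]^E$, a configuration $\sigma\in\{-1,1\}^V$ has the value
\begin{equation}\label{eq:H}
\hH(\sigma)=-\frac12\sum_{uv\in E}X_{uv}\,\sigma(u)\sigma(v),
\end{equation}
which differs by a constant from the weight of the cut defined by $\sigma$. A \textbf{move} changes the sign of one vertex. Its \textbf{gain} is the resulting change in $\hH$, and a sequence of moves is \textbf{improving} if all its gains are positive. The local max-cut problem asks for a configuration from which no move has positive gain. The \emph{FLIP algorithm} finds one by making improving moves for as long as it can, and an \emph{implementation} of FLIP is a way of choosing the initial configuration and the moves. This process is also the better-response dynamics of the party affiliation game \cite{FPT} and the asynchronous dynamics of a Hopfield network \cite{Hop}.

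Local max-cut is complete for the class PLS of \cite{JPY}, as shown in \cite{SY}, and FLIP can take exponentially many steps even when $\Delta=4$ \cite{MT,MS}. Smoothed analysis \cite{ST} seeks to explain why such behavior is not seen in practice. In this model the weights $X_e\in[-1,1]$ are independent random variables, each with a density bounded by $\phi$. We write $T=T(G,X)$ for the length of the longest improving sequence from any initial configuration, so that $T$ bounds the number of steps of all implementations at once. \textbf{With high probability} means with probability $1-o(1)$ as $n\to\infty$. Logarithms are in base two, and we assume throughout that $n$ exceeds a universal constant.

Etscheid and R\"oglin \cite{ER} proved that $T\le\phi n^{O(\log n)}$ with high probability on every graph, and Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang \cite{CGVYZ} improved this to $\phi n^{O(\sqrt{\log n})}$. For the complete graph, Angel, Bubeck, Peres and Wei \cite{ABPW} gave a polynomial bound, later reduced to $O(\phi n^{7.83})$ in \cite{BCC}. Polynomial bounds are also known when $\Delta=O(\log n)$ \cite{ET,GGM} and when the arboricity is at most $(\log n)^{1-\delta}$ \cite{Sch}. All these arguments control the slowest progress that is possible anywhere in the graph. Even for bounded degree this can be as small as $1/n$, so they do not go below $n^2$.

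It was conjectured in \cite{ABPW} that on the complete graph the truth is quasi-linear, namely $T\le n(\phi\log n)^{O(1)}$, and it was suggested there that this could hold on arbitrary graphs. Our main result is an almost-linear bound for all graphs whose degrees are not too large.

\begin{theorem}\label{T:main}
There is a universal constant $C$ such that the following holds. Let $G$ have maximum degree at most $\Delta$, and let the weights $X_e\in[-1,1]$ be independent with densities bounded by $\phi$. Then for every $t\ge1$,
\[
\P\Big(T>t\,\phi\, n\,\big(\Delta\, 2^{\sqrt{\log n}}\big)^{C\log\log n}\Big)\le\frac1{nt^2}.
\]
\end{theorem}

\begin{corollary}\label{C:main}
If $\log\Delta=o(\log n/\log\log n)$, then every implementation of FLIP stops within $\phi\, n^{1+o(1)}$ steps, with high probability and in expectation.
\end{corollary}

The bound in expectation follows by integrating over $t$. Since the list of improving moves can be updated with $O(\Delta)$ operations per step, a local max-cut of such a graph is found in total time $\phi\, n^{1+o(1)}$. Outside this range, Theorem \ref{T:main} still gives a polynomial bound for $\Delta\le n^{O(1/\log\log n)}$, and $\phi n^{O(\log\log n)}$ for any $\Delta$.

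Both $\Delta$ and the unexpected term $2^{\sqrt{\log n}}$ have to appear.

\begin{theorem}\label{T:lower}
There is a constant $c>0$ for which the following instances exist, each with $n$ vertices and with independent weights in $[-1,1]$ of density $\phi=O(\log n)$.
\begin{enumerate}
\item[(i)] A graph of maximum degree $6$ on which $T\ge n\,2^{c\sqrt{\log n}}$ with high probability.
\item[(ii)] For any $\log n\le\Delta\le n$, a tree of maximum degree at most $\Delta$ on which $T\ge c\,n\sqrt\Delta$ with high probability.
\end{enumerate}
\end{theorem}

Taking the better of the two gives $T\ge n(\Delta2^{\sqrt{\log n}})^{\Omega(1)}$ for every $\Delta\ge6$. Thus Theorem \ref{T:main} is tight for all such degrees up to the factor $\log\log n$ in the exponent. In particular the quasi-linear bound fails on graphs of bounded degree, and the almost-linear bound fails on trees once $\Delta\ge n^{\Omega(1)}$. For very small degrees the factor $\log\log n$ can be removed.

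\begin{theorem}\label{T:small}
Under the assumptions of Theorem \ref{T:main}, with high probability $T\le\phi\, n\,2^{O(\Delta+\sqrt{\log n})}$.
\end{theorem}

\begin{remark}
The long sequences in Theorem \ref{T:lower} use an initial configuration and a choice of moves that depend on the weights. They do not rule out a quasi-linear bound for a particular implementation, or for graphs of bounded degree with constant $\phi$. They also do not concern the complete graph.
\end{remark}

Call a move \textbf{$\eps$-large} if its gain exceeds $\eps$. Most of our work goes into showing that such moves cannot be very rare.

\begin{proposition}\label{P:main}
There is a universal constant $C_0$ such that the following holds. Let $t\ge1$ and
\begin{equation}\label{eq:eps}
\frac1\eps=t\,\phi\,\big(\Delta\, 2^{\sqrt{\log n}}\big)^{C_0\log\log n}.
\end{equation}
With probability at least $1-1/(nt^2)$, for every $k$, every improving sequence with $k$ moves that are $\eps$-large has length at most $5^{\sqrt{\log n}}(n+k)$.
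\end{proposition}

Theorem \ref{T:main} follows. Indeed, the values of $\hH$ lie in an interval of length $|E|\le n\Delta$, so $k\le n\Delta/\eps$. Since $\phi\ge1/2$ we have $\eps\le1$, and hence $T\le2\cdot5^{\sqrt{\log n}}\,n\Delta/\eps$. We may therefore take $C=C_0+1$.

We have not been able to close the gap between Theorems \ref{T:main} and \ref{T:lower}, and we expect the lower bound to have the right form.

\begin{conjecture}
Under the assumptions of Theorem \ref{T:main}, with high probability $T\le\phi\, n\,(\Delta2^{\sqrt{\log n}})^{O(1)}$.
\end{conjecture}

Section \ref{sec:prelim} outlines the argument and proves Theorem \ref{T:small}. Sections \ref{sec:comb} and \ref{sec:union} prove Proposition \ref{P:main}, and Section \ref{sec:lower} proves Theorem \ref{T:lower}.

\section{Preliminaries}\label{sec:prelim}

Throughout Sections \ref{sec:prelim}--\ref{sec:union} we set
\[
b=\big\lceil\sqrt{\log n}\,\big\rceil .
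\]
The gain of moving $v$ from the configuration $\sigma$ is $\sigma(v)\sum_{u\sim v}X_{uv}\sigma(u)$. Following \cite{ER}, we add the gains of two consecutive moves of the same vertex $v$. If these moves are made from $\sigma$ and $\sigma'$, then $\sigma'(v)=-\sigma(v)$. The sum of the gains is therefore $\langle\alpha,X\rangle$, where
\begin{equation}\label{eq:alpha}
\alpha_{uv}=\sigma(v)\big(\sigma(u)-\sigma'(u)\big)\quad\text{for }u\sim v,
\end{equation}
and $\alpha$ vanishes on all other edges. Vertices that stay put between the two moves do not contribute to $\alpha$.

A \textbf{vector at $v$} is an element of $\{-2,0,2\}^E$ supported on the edges incident to $v$. We call it \textbf{small} if $\langle\alpha,X\rangle\in(0,2\eps]$. A small vector is non-zero. If two consecutive moves of $v$ are improving and neither is $\eps$-large, then the vector \eqref{eq:alpha} is small.

\subsection{Plan of the analysis}

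The approach of \cite{ER,ABPW,CGVYZ} is a union bound. One finds a part of the sequence that produces many linearly independent small vectors. Each of them contributes a factor of about $\phi\eps$ to the probability, while each move contributes a factor of about $n$ to the number of sequences. There are two obstacles to an almost-linear bound.

The first is that the factor $n$ per move forces $\eps\le1/n$. We avoid it by rearranging the sequence into blocks, each involving about $b$ vertices that lie close together in $G$. The location of a block costs a factor $n$, but this cost is now shared by $b$ vertices. The price is that a block may contain up to $4^b$ moves. Balancing $n^{1/b}$ against $4^b$ is the source of the term $2^{\sqrt{\log n}}$.

The second is that a long sequence may use the same small vector many times, and a union bound can charge for it only once. Passing to a well-chosen segment does not solve this: as shown in \cite{ABPW}, the repetitions can be spread evenly over $\log n$ time scales. Instead we split time recursively along a binary tree and apply Markov's inequality at every node. The bounds obtained for two sibling nodes hold for the realized weights, so they can be multiplied even when they involve the same weights. This lets us charge a vertex once in each of many disjoint nodes, on all scales together. The idea of adding up contributions over nested scales was suggested by the lower bound for priority encoding transmission \cite{PET}. We will show that a suitable tree charges a fraction $\Omega(1/\log\log n)$ of the repetitions between blocks.

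\subsection{Separating the randomness}

Vectors at two adjacent vertices may involve the same weight. To deal with this, say that a set $A\subseteq V$ \textbf{exposes} a vector $\alpha$ at $v$ if $v\in A$ and $\alpha_{vz}\neq0$ for some $z\notin A$.

\begin{lemma}\label{L:family}
There is a family $\cA$ of at most $2n$ subsets of $V$ with the following property. For any finite list of non-zero vectors, each at a specified vertex, some $A\in\cA$ exposes at least a quarter of the list.
\end{lemma}

\begin{proof}
Give the vertices distinct non-zero labels $\kappa(v)\in\mathbb{F}_2^q$, where $2^q\le2n$. For $x\in\mathbb{F}_2^q$ let $A_x=\{v:\langle x,\kappa(v)\rangle=1\}$. If $x$ is uniform and $v\ne z$, then $\P(v\in A_x,\ z\notin A_x)=1/4$. So each vector in the list is exposed with probability at least $1/4$.
\end{proof}

For a fixed set $A$ and $v\in A$, let $Y_v=(X_{vz})_{z\sim v,\,z\notin A}$.

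\begin{lemma}\label{L:proba}
Fix $A$, and condition on the weights of all edges with both or neither of their endpoints in $A$. Then the $Y_v$, $v\in A$, are independent. If $A$ exposes a vector $\alpha$ at $v$, then the event that $\alpha$ is small depends only on $Y_v$, and it has probability at most $\phi\eps$.
\end{lemma}

\begin{proof}
The $Y_v$ involve disjoint sets of edges, and every edge at $v$ either belongs to $Y_v$ or has been conditioned on. Choose $z\notin A$ with $\alpha_{vz}=\pm2$. Given all other weights, $\alpha$ is small only if $X_{vz}$ lies in a given interval of length $\eps$.
\end{proof}

\subsection{Very small degrees}

When $\Delta$ is very small we can afford to list all the vectors at a vertex, and the second obstacle does not arise.

\begin{proof}[Proof of Theorem \ref{T:small}]
Choose $\eps$ so that $\phi\eps=2^{-16(\Delta+b)}$, and call a vertex \emph{fragile} if some vector at it is small. A connected set of $b$ vertices is the range of a walk with $2(b-1)$ steps, so there are at most $n\Delta^{2b}$ such sets. Given the set, there are at most $3^{\Delta b}$ ways to choose a non-zero vector at each of its vertices. By Lemmas \ref{L:family} and \ref{L:proba}, the chosen vectors are all small with probability at most $(\phi\eps)^{b/4}$. Hence a connected set of $b$ fragile vertices exists with probability at most
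\[
n\,\Delta^{2b}\,3^{\Delta b}\,2^{-4b(\Delta+b)}\le n\,2^{-4b^2}\le n^{-3}.
\]
Suppose there is no such set, and consider an improving sequence. Of two consecutive moves of a non-fragile vertex, at least one is $\eps$-large. So the number $F$ of moves of non-fragile vertices is at most $n+2n\Delta/\eps$.

Now let $S$ be a connected component of the set of fragile vertices, so $|S|<b$. While no outside neighbor of $S$ moves, the moves in $S$ strictly increase a fixed function of $\sigma|_S$. There are thus fewer than $2^b$ of them in any such period. Each non-fragile vertex is adjacent to at most $\Delta$ components. The total length is therefore at most $F+2^b(n+\Delta F)\le\phi\, n\,2^{O(\Delta+b)}$.
\end{proof}

\section{Blocks and cherries}\label{sec:comb}

This section contains the two combinatorial ingredients of Proposition \ref{P:main}. No probability is involved.

\subsection{Rearranging a sequence into local blocks}

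Two moves \textbf{commute} if they are made at distinct, non-adjacent vertices. Exchanging two consecutive commuting moves changes neither of their gains. A \textbf{rearrangement} of a sequence is the result of any number of such exchanges, as in the commutation monoids of Cartier and Foata \cite{CF}. A rearrangement of an improving sequence is improving and has the same number of $\eps$-large moves.

\begin{lemma}\label{L:blocks}
Every improving sequence has a rearrangement that consists of blocks $B_1,\dots,B_\ell$, followed by at most $n2^b$ further moves, with the following property. The set $S_i$ of vertices that move in $B_i$ satisfies $b\le|S_i|<2b$, and it is contained in a connected set of at most $2b$ vertices. In particular, the sequence has length at most $4^b(\ell+n)$.
\end{lemma}

\begin{proof}
We read the moves in order, keeping a list of \emph{pending} moves that have been read but not yet placed in a block. A \emph{cluster} is a connected component of the subgraph induced by the vertices with pending moves. We maintain the property that each cluster has at most $b$ vertices.

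Suppose the next move is at $v$, and consider the clusters that contain $v$ or a neighbor of $v$. As long as these have at least $b$ vertices in total, we do the following. Select them one at a time until the selected clusters have at least $b$ vertices, and hence at most $2b-1$. Remove their pending moves from the list, and output these moves, in order, as the next block. The removed moves commute with all other pending moves, so this is a rearrangement. The selected clusters together with $v$ form a connected set of at most $2b$ vertices.

Once the remaining clusters that contain $v$ or a neighbor of $v$ have fewer than $b$ vertices in total, we append the move at $v$ to the list. The new cluster has at most $b$ vertices, as required.

An improving sequence never repeats a configuration, so if it involves $s$ vertices it has fewer than $2^s$ moves. Each block therefore has fewer than $4^b$ moves. The moves still pending at the end can be grouped by cluster, so there are at most $n2^b$ of them.
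\end{proof}

We retain only a short description of each block. The \textbf{summary} of a block with vertex set $S$ consists of $S$ and the restrictions to $S$ of the following $2|S|+2$ configurations:
\begin{itemize}
\item those at the start and at the end of the block;
\item for each $v\in S$, those just before the first and just before the last move of $v$ in the block.
\end{itemize}
Let $\Sigma$ be the alphabet of all objects of this form. That is, a letter $a\in\Sigma$ is a set $S(a)$ of fewer than $2b$ vertices, contained in a connected set of at most $2b$ vertices, together with $2|S(a)|+2$ arbitrary sign patterns on it. The connected set is the range of a walk with $4b$ steps that is allowed to stand still. Hence $|\Sigma|\le n(\Delta+1)^{4b}\,2^{2b}\,2^{8b^2}$, and as $\log n\le b^2$,
\begin{equation}\label{eq:K}
\log|\Sigma|\le11\,b\,(b+\log\Delta).
\end{equation}

A vertex $v$ \textbf{occurs} at position $i$ of a word $w$ over $\Sigma$ if $v\in S(w_i)$. An \textbf{arc} of $w$ is a triple $(v,i,j)$ such that $i<j$ are consecutive occurrences of $v$.

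If $w$ is the word of summaries of consecutive blocks, then the arc $(v,i,j)$ corresponds to two consecutive moves of $v$: the last one in block $i$ and the first one in block $j$. Their vector \eqref{eq:alpha} can be read from $w_i,\dots,w_j$, as follows. If $u$ occurs at none of the positions $i,\dots,j$, then $\alpha_{uv}=0$. Otherwise, $\sigma(u)$ is recorded in $w_i$ if $u$ occurs there, and if not, it is the starting value of $u$ at its first occurrence after $i$. Likewise $\sigma'(u)$ is recorded in $w_j$ if $u$ occurs there, and if not, it is the final value of $u$ at its last occurrence before $j$.

We use this recipe to assign a vector at $v$ to every arc $(v,i,j)$ of every word over $\Sigma$, whether or not the word comes from a sequence of moves. An arc is called small, or exposed by $A$, if its vector is.

\subsection{Finding a tree with many cherries}

Let $N=2^L$, and index the positions of a word of length $N$ by $0,\dots,N-1$. In this subsection and in Section \ref{sec:union}, a \textbf{tree} is a binary tree whose nodes are intervals of positions. The root is the whole interval, the leaves are single positions, and every other node is the disjoint union of its two children.

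An arc $(v,i,j)$ is a \textbf{cherry} of the tree if the smallest node containing $i$ and $j$ contains no other occurrence of $v$. We say that the cherry is \textbf{at} that node. In this case $v$ occurs exactly once in each of the two children.

The balanced tree may have few cherries, for instance when the gaps between the occurrences of a vertex grow very quickly. However, a short list of unbalanced trees is enough for all words.

\begin{lemma}\label{L:trees}
Let $r=\lceil\log L\rceil$. There are $2r+1$ trees such that, for every word of length $N$, one of them has at least a fraction $1/(4r+2)$ of the arcs as cherries.
\end{lemma}

\begin{proof}
For $i<j$, let the \emph{height} $h(i,j)\in\{1,\dots,L\}$ be the least $h$ such that $\lfloor i/2^h\rfloor=\lfloor j/2^h\rfloor$. Fix $c\in\{0,\dots,r\}$. The \emph{$c$-band} with index $\beta\ge1$ is the set of integers in $((\beta-1)2^c,\,\beta2^c]$. For $\beta\ge0$, a \emph{cell of level $\beta$} is a class of positions with the same value of $\lfloor i/2^{\beta2^c}\rfloor$. Thus $h(i,j)$ lies in the $c$-band with index $\beta$ exactly when $i$ and $j$ are in the same cell of level $\beta$ but in different cells of level $\beta-1$.

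We define a tree $\cT_c^+$ as follows. Suppose a cell of level $\beta$ consists of the cells $D_1,\dots,D_s$ of level $\beta-1$, from left to right. Then for $a<s$ the interval $D_a\cup\dots\cup D_s$ is a node, with children $D_a$ and $D_{a+1}\cup\dots\cup D_s$. The tree $\cT_c^-$ is defined in the same way with left and right exchanged. For $c=0$ both are the balanced tree $\cT_0$, so we have $2r+1$ trees.

Let a vertex $v$ occur at positions $p_1<\dots<p_{q+1}$, with $q\ge1$. Put $h_i=h(p_i,p_{i+1})$ for $1\le i\le q$, and $h_0=h_{q+1}=\infty$. Consecutive heights are distinct, because a dyadic interval has only two halves.

Suppose $h_i$ lies in the $c$-band with index $\beta$. The smallest node of $\cT_c^+$ containing $p_i$ and $p_{i+1}$ begins with the cell of level $\beta-1$ that contains $p_i$, and it extends to the end of the enclosing cell of level $\beta$. Consequently,
\begin{equation}\label{eq:cherry}
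\text{arc $i$ of $v$ is a cherry of $\cT_c^+$ if }\ h_{i-1}>(\beta-1)2^c\ \text{ and }\ h_{i+1}>\beta2^c .
\end{equation}
In particular, every local minimum of the sequence $(h_i)$ gives a cherry of $\cT_0$.

Starting from each local minimum, take the maximal increasing run of $h_1,\dots,h_q$ going to the right, and the maximal increasing run going to the left. Every index belongs to one of these runs.

Consider a run going to the right, with $s$ terms. The bands contained in $[1,2^r]$ form a complete binary tree under inclusion, and the terms of the run are $s$ distinct leaves of it. So there are exactly $s-1$ bands both of whose halves contain a term. These have $c\ge1$, and at most $r$ of them contain the last term of the run. Take any one of the others, say a $c$-band, and let $h_i$ be the largest term of the run in it. Then $h_{i-1}$ is in the same band and $h_{i+1}$ is in a higher one. By \eqref{eq:cherry}, arc $i$ is a cherry of $\cT_c^+$.

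Different bands give different pairs $(c,i)$, and different runs going to the right are disjoint. So the run accounts for at least $s-(r+1)$ cherries among $\cT_1^+,\dots,\cT_r^+$. The runs going to the left are treated symmetrically, using $\cT_1^-,\dots,\cT_r^-$.

Write $\chi(\cT)$ for the number of cherries of $\cT$. Summing over all vertices and all runs, of which there are at most $2\chi(\cT_0)$, we find that the number of arcs is at most
\[
2(r+1)\chi(\cT_0)+\sum_{c=1}^r\big(\chi(\cT_c^+)+\chi(\cT_c^-)\big).
\]
The coefficients add up to $4r+2$, which proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{P:main}}\label{sec:union}

\subsection{A union bound along a tree}

The next lemma says that no word has many small cherries. It makes no assumption on the rank of their vectors, which may be far smaller than their number.

\begin{lemma}\label{L:union}
Fix a tree on $N=2^L$ positions, a set $A\subseteq V$ and a number $Q>1$. Let $p=1/(6L)$ and $\lambda=p^2/(\phi\eps)$, and assume $\lambda>1$. With probability at least $1-N/Q$, every word in $\Sigma^N$ has at most
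\[
\frac{N\log\big(|\Sigma|\,Q\,e^b\big)}{\log\lambda}
\]
cherries that are small and exposed by $A$.
\end{lemma}

\begin{proof}
We condition as in Lemma \ref{L:proba}, so that the remaining randomness consists of the independent vectors $Y_v$, $v\in A$.

A \emph{marked word} $\omega$ on a node $I$ is a word in $\Sigma^I$ together with a set of \emph{marked} arcs. Each marked arc is required to be exposed by $A$, and to be a cherry at $I$ or at a descendant of $I$. This notion does not involve the weights. Let $M(\omega)\subseteq A$ be the set of vertices that have a marked arc, and put
\[
\wt(\omega)=\lambda^{\text{number of marked arcs}}\cdot\one\{\text{all marked arcs are small}\}.
\]
Then $\wt(\omega)$ depends only on $(Y_v)_{v\in M(\omega)}$. For $R\subseteq A$, define
\[
Z_I=\sum_\omega\wt(\omega),\qquad Z_I^R=\sum_{\omega:\ M(\omega)\cap R=\emptyset}\wt(\omega),
\]
where the sums are over marked words on $I$. Note that $Z_I^R\le Z_I$, and that $Z_I^R$ does not depend on $(Y_v)_{v\in R}$.

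We define numbers $z_I$ recursively. For a leaf, $z_I=|\Sigma|=Z_I$. If $I$ has children $J$ and $K$, named so that $|J|\le|K|$, then
\[
z_I=Q\,e^{6pb|J|}\,z_Jz_K .
\]
Let $\mathcal G$ be the event that $Z_J\le z_J$ and $Z_K\le z_K$. We claim that
\begin{equation}\label{eq:step}
\E\big[Z_I\one_{\mathcal G}\big]\le e^{6pb|J|}\,z_Jz_K .
\end{equation}

A marked word on $I$ is determined by a marked word $\omega$ on $J$, a marked word $\omega'$ on $K$, and the set $U$ of vertices that have a marked cherry at $I$ itself. Each $v\in U$ occurs exactly once in $\omega$ and exactly once in $\omega'$. So $U$ is disjoint from both $M(\omega)$ and $M(\omega')$, and it is contained in the set $S(\omega)$ of vertices that occur in $\omega$. Also $M(\omega)\subseteq S(\omega)$ and $|S(\omega)|\le2b|J|$. We can write
\[
Z_I=\sum_\omega\ \sum_{U\subseteq S(\omega)\cap A\setminus M(\omega)}\wt(\omega)\,\Gamma(\omega,U),
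\]
where $\Gamma(\omega,U)$ is the sum of
\[
\lambda^{|U|}\,\wt(\omega')\,\one\{\text{the cherries at $I$ of the vertices in $U$ are small}\}
\]
over those $\omega'$ for which $(\omega,\omega',U)$ defines a marked word on $I$. For such $\omega'$ the factor $\wt(\omega')$ does not depend on $Y_U=(Y_v)_{v\in U}$. Integrating over $Y_U$ and using Lemma \ref{L:proba}, we get
\begin{equation}\label{eq:Gamma}
\E_{Y_U}\,\Gamma(\omega,U)\le(\lambda\phi\eps)^{|U|}Z_K^U=p^{2|U|}Z_K^U .
\end{equation}

We cannot apply \eqref{eq:Gamma} directly, because $\mathcal G$ depends on $Y_U$. To get around this, let $R\subseteq A$ be an auxiliary random set containing each vertex independently with probability $p$. For disjoint $U$ and $M(\omega)$,
\[
\P_R\big(U\subseteq R,\ M(\omega)\cap R=\emptyset\big)\ge p^{|U|}(1-p)^{2b|J|}.
\]
Moreover, $\mathcal G$ implies that $Z_J^R\le z_J$ and $Z_K^U\le z_K$. Hence $\E[Z_I\one_{\mathcal G}]$ is at most
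\[
(1-p)^{-2b|J|}\ \E_R\sum_{\omega:\ M(\omega)\cap R=\emptyset}\ \sum_{U\subseteq S(\omega)\cap R}p^{-|U|}\,
\E\Big[\wt(\omega)\,\one\{Z_J^R\le z_J\}\,\one\{Z_K^U\le z_K\}\,\Gamma(\omega,U)\Big].
\]
Since $U\subseteq R$, the first three factors in the inner expectation do not depend on $Y_U$. By \eqref{eq:Gamma}, that expectation is at most
\[
p^{2|U|}\,z_K\,\E\big[\wt(\omega)\,\one\{Z_J^R\le z_J\}\big].
\]
The sum of $p^{|U|}$ over $U\subseteq S(\omega)\cap R$ is at most $(1+p)^{2b|J|}$. Summing what remains over $\omega$ gives $\E[Z_J^R\,\one\{Z_J^R\le z_J\}]\le z_J$. As $(1+p)/(1-p)\le e^{3p}$ for $p\le1/2$, this proves \eqref{eq:step}.

By \eqref{eq:step} and Markov's inequality, the probability that $Z_I>z_I$ while $\mathcal G$ holds is at most $1/Q$. If the inequality $Z_I\le z_I$ fails at the root, then it fails at some node whose children both satisfy it. There are $N-1$ internal nodes, so it holds at the root with probability at least $1-N/Q$.

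On the way from a leaf to the root, the size of the node at least doubles each time we come from the smaller child. So the sum of $|J|$ over all internal nodes is at most $NL$, and
\[
z_{\mathrm{root}}\le|\Sigma|^N\,Q^N\,e^{6pbNL}=\big(|\Sigma|\,Q\,e^b\big)^N .
\]
Finally, if some word has $s$ cherries that are small and exposed by $A$, then marking all of them shows that $\lambda^s\le Z_{\mathrm{root}}$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Let $N=2^L$ be the power of two with $n\log n\le N<2n\log n$, and let $r=\lceil\log L\rceil\le2\log\log n$. Take $Q=n^4t^2$. By \eqref{eq:K},
\[
\log\big(|\Sigma|\,Q\,e^b\big)\le17\,b\,(b+\log\Delta)+2\log t .
\]
On the other hand, by \eqref{eq:eps}, the parameter $\lambda$ of Lemma \ref{L:union} satisfies
\[
\log\lambda=\log t+C_0\big(\sqrt{\log n}+\log\Delta\big)\log\log n-2\log(6L).
\]
We have $40r\le b$ for large $n$. Therefore, if $C_0$ is a large enough constant,
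\begin{equation}\label{eq:lambda}
\log\lambda>\frac{20r}{b}\,\log\big(|\Sigma|\,Q\,e^b\big).
\end{equation}

Apply Lemma \ref{L:union} to each of the $2r+1$ trees of Lemma \ref{L:trees} and each of the sets $A\in\cA$ of Lemma \ref{L:family}. The total probability of failure is at most
\[
(2r+1)\cdot2n\cdot\frac NQ\le\frac1{nt^2}.
\]
Assume that no failure occurs. Small vectors are non-zero, so a quarter of the small cherries of any word are exposed by a single $A\in\cA$. By \eqref{eq:lambda}, we conclude that
\begin{equation}\label{eq:few}
\text{in each of the $2r+1$ trees, every word in $\Sigma^N$ has fewer than $\dfrac{bN}{5r}$ small cherries.}
\end{equation}

Now take an improving sequence with $k$ moves that are $\eps$-large, and rearrange it into $\ell$ blocks as in Lemma \ref{L:blocks}. We claim that any $N$ consecutive blocks contain more than $n$ moves that are $\eps$-large.

Suppose not, and let $w\in\Sigma^N$ be the word of their summaries. At least $b$ vertices occur at each position, so $w$ has at least $bN-n$ arcs. An arc is small unless one of its two moves is $\eps$-large, and each move belongs to at most two arcs. So at most $2n$ arcs are not small. By Lemma \ref{L:trees}, in one of the trees the number of small cherries of $w$ is at least
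\[
\frac{bN-n}{4r+2}-2n\ge\frac{bN}{5r},
\]
where we used $N\ge n\log n$ and that $n$ is large. This contradicts \eqref{eq:few} and proves the claim.

It follows that $\ell\le N(k/n+1)\le2(n+k)\log n$. By Lemma \ref{L:blocks}, the sequence has length at most $4^b(\ell+n)\le5^{\sqrt{\log n}}(n+k)$.
\end{proof}

\section{A graph that sends all its energy to one place}\label{sec:lower}

In this section we prove Theorem \ref{T:lower}. Among polynomially many copies of a gadget of size about $\sqrt{\log n}$, one will by chance have geometrically decreasing weights. This copy responds to a single move with $2^{\Omega(\sqrt{\log n})}$ moves. We build a graph in which that copy, whichever it turns out to be, can be triggered almost $n$ times. The gadget triples the number of moves from one level to the next, an idea taken from the worst-case construction of Michel and Scott \cite{MS}. Ours is simpler, since we are free to choose the order of the moves.

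\subsection{The construction}

Let $D$ be an integer of order $\log n$, to be specified below. Every edge $e$ has a \emph{nominal value} in $[0,20D+10]$. We let $J_e$ be the nominal value plus an independent uniform variable on $[-1,1]$, and we set
\[
X_e=-\frac{J_e}{20D+11}.
\]
Then $|X_e|\le1$ and $\phi=O(\log n)$. The \textbf{field} on $v$ is $\sum_{u\sim v}J_{uv}\sigma(u)$. A move is improving exactly when it takes $v$ to the sign of its (non-zero) field. Put $w_j=10(2D+1-j)$ for $0\le j\le2D$. We use three parts.

The \textbf{pump} is a complete ternary tree of depth $D$ with root $\rho$, in which each leaf is also joined to its own \emph{anchor} vertex. The anchor edges have nominal value $w_0$. The edges between heights $j-1$ and $j$ have nominal value $w_j$, where the leaves have height $0$.

The \textbf{splitter} is a second complete ternary tree of depth $D$ with the same root $\rho$. Its edges between depths $j-1$ and $j$ have nominal value $w_{D+j}$.

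An \textbf{amplifier} has $s=\lfloor\sqrt D/4\rfloor$ levels and is attached to a vertex $y_0$. Level $i$ consists of vertices $a_i,b_i,c_i,y_i$, and each of $a_i,b_i,c_i$ is joined to both $y_{i-1}$ and $y_i$. All these edges have nominal value $0$. Write $W_i=10^{-i}$. The amplifier is \textbf{good} if, for every $i$, the values of $J$ on the edges
\[
y_{i-1}a_i,\quad y_{i-1}b_i,\quad y_{i-1}c_i,\quad a_iy_i,\quad b_iy_i,\quad c_iy_i
\]
are within $W_i/10$ of $2W_i,\,-2W_i,\,2W_i,\,W_i,\,W_i,\,W_i$, respectively. This has probability
\[
\prod_{i=1}^s(W_i/10)^6=10^{-3s(s+3)}\ge2^{-D}
\]
for large $D$.

If a construction uses fewer than $n$ vertices, the remaining ones form a path attached to an anchor, with nominal values $0$. They will never move.

\subsection{Analysis of the construction}

Both the pump and the amplifier rely on the following observation. Suppose three vertices start with signs $(x,-x,x)$ and are moved in cyclic order. Then they are never unanimous, and their majority changes at every move. After three moves their signs are $(-x,x,-x)$.

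\begin{lemma}\label{L:pump}
Suppose the field on $\rho$ from outside the pump always has absolute value less than $w_D-3$. Then, from a suitable configuration of the pump, there is an improving sequence of moves in the pump in which $\rho$ moves $3^D$ times.
\end{lemma}

\begin{proof}
Start with $\sigma(\rho)=1$. Give the children of a vertex of sign $x$ the signs $(x,-x,x)$, and give each anchor the sign opposite to that of its leaf. To \emph{toggle} a leaf, we move it. To toggle any other vertex, we toggle its next child in cyclic order and then move the vertex itself.

Toggling $\rho$ a total of $3^D$ times moves each leaf exactly once. This move is improving, since $w_0-1>w_1+1$. When a vertex at height $j\ge1$ moves, two of its three children already have its new sign. The children therefore contribute a field of at least $w_j-3$ in that direction. For $j<D$ the parent contributes at most $w_{j+1}+1=w_j-9$ in absolute value, and for $j=D$ we use the hypothesis.
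\end{proof}

An amplifier is \textbf{at rest} from level $i$ on if $a_j,c_j,y_j$ have the sign of $y_{j-1}$ and $b_j$ has the opposite sign, for every $j\ge i$.

\begin{lemma}\label{L:amp}
Suppose a good amplifier is at rest from level $1$ on, and then $y_0$ moves. Then there is an improving sequence of at least $3^s$ moves in levels $1,\dots,s$, after which the amplifier is again at rest from level $1$ on.
\end{lemma}

\begin{proof}
We define a routine for level $i$, to be run just after $y_{i-1}$ has moved. For $x=a_i,b_i,c_i$ in turn, we move $x$, then move $y_i$, and then run the routine for level $i+1$ if $i<s$.

The move of $x$ is improving, because $y_{i-1}$ contributes a field of at least $1.9W_i$ in its favor, while $y_i$ contributes at most $1.1W_i$ in absolute value. This move changes the majority of $a_i,b_i,c_i$. These three vertices now contribute a field of at least $0.7W_i$ in favor of moving $y_i$. Level $i+1$ contributes at most $3\cdot2.1\,W_{i+1}=0.63W_i$ in absolute value, so the move of $y_i$ is improving as well.

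Each of $a_i,b_i,c_i,y_i$ moves an odd number of times. By downward induction on $i$, the routine leaves the amplifier at rest from level $i$ on. In the routine for level $1$, the vertex $y_s$ moves $3^s$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lower}]
(i) Take the pump and the splitter, and attach an amplifier to each of the $3^D$ leaves of the splitter. This graph has maximum degree $6$ and at most $(4s+4)3^D$ vertices. Let $D$ be as large as possible subject to $(4s+4)3^D\le n$. Then $3^D=\Omega(n/\sqrt{\log n})$ and $s=\Omega(\sqrt{\log n})$.

The amplifiers are independent, so with probability at least $1-\exp(-(3/2)^D)$ one of them is good. Let $\rho=u_0,u_1,\dots,u_D=y_0$ be the path in the splitter leading to it. Initially, all the $u_j$ have sign $1$, the good amplifier is at rest, and the pump is as in Lemma \ref{L:pump}. For $j<D$, the two children of $u_j$ in the splitter that are not on the path get opposite signs, and they never move.

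For $j<D$, the total field on $u_j$ from its three children in the splitter is at most
\[
(w_{D+j+1}+1)+2=w_{D+j}-7
\]
in absolute value. The field on $u_D$ from its amplifier is at most $3=w_{2D}-7$ in absolute value. In particular, the hypothesis of Lemma \ref{L:pump} holds. After each move of $\rho$, we move $u_1,\dots,u_D$ in turn. These moves are improving, since $u_{j-1}$ contributes a field of at least $w_{D+j}-1$ to $u_j$. We then apply Lemma \ref{L:amp} and return to the pump. This gives an improving sequence of length at least $3^D3^s\ge n\,2^{c\sqrt{\log n}}$.

(ii) Take the largest pump with at most $n/2$ vertices, so that $3^D=\Omega(n)$. Attach $d=\min(\Delta-3,\lfloor n/2\rfloor)$ new leaves to $\rho$, by edges of nominal value $0$. The result is a tree of maximum degree at most $\Delta$, and $d\ge\Delta/3$.

The number of new edges with $0<|J_e|\le d^{-1/2}$ is binomial with mean $\sqrt d$, and $d\to\infty$. So with high probability we can select $\lfloor\sqrt d/2\rfloor$ of them. Each selected leaf starts with the sign of its field. The other new leaves never move. We choose their signs one at a time so that their total field on $\rho$ stays in $[-1,1]$.

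The field on $\rho$ from all the new leaves is then always at most $3/2$ in absolute value, so Lemma \ref{L:pump} applies. After each move of $\rho$ we move all the selected leaves, and these moves are improving. The resulting sequence has length at least $3^D\lfloor\sqrt d/2\rfloor\ge c\,n\sqrt\Delta$.
\end{proof}

\end{document}
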